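# A Homological h-Principle for Spaces of Symplectic Hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Symplectic submanifolds of codimension at least four obey an h-principle, which yields homological stability for symplectic subsurfaces in ambient dimension at least six. In codimension two, and hence for surfaces in four-manifolds, that h-principle fails. We prove a homological replacement. On every closed integral symplectic manifold, Donaldson's asymptotically holomorphic, uniformly transverse sections of $E\otimes L^k$ have the integral homology of a space of continuous sections of a jet bundle. This holds up to a change of the defining constants, in a range of degrees tending to infinity with $k$. Degree zero is the existence and uniqueness theorem of Donaldson and Auroux.

We deduce that the scanning map on the space of all symplectic hypersurfaces of large degree is split surjective on homology in the same range, with a canonical splitting.

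## 1. Introduction

A submanifold of $X$ determines at each point of $X$ an affine subspace of the tangent space: its best linear approximation, or the empty set if it passes far away. This defines the **scanning map** from a space of submanifolds to a space of sections of a bundle over $X$. It is often a homology isomorphism in a range of degrees that grows with the complexity of the submanifolds. McDuff [McD75] proved this for configurations of points. Cantero and Randal-Williams [CRW17] proved it for surfaces of large genus in simply-connected manifolds of dimension at least five.

Kastenholz [Kas18] extended their stability theorem to subsurfaces with tangential structure. Using an h-principle, he deduced homological stability for pointed symplectic subsurfaces of simply-connected symplectic manifolds of dimension at least six, with a view towards moduli spaces of $J$-holomorphic curves. This argument cannot reach dimension four. There the h-principle is false: a homology class can contain infinitely many non-isotopic symplectic tori [FS99].

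Two kinds of positive results are known in codimension two. Donaldson [Don96] constructed symplectic hypersurfaces of large degree, and Auroux [Aur97, Aur01] showed with a one-parameter version of the construction that they are unique up to isotopy. Singular sections have real codimension two, so families with more parameters cannot in general be made transverse by perturbation. For projective varieties, Aumonier [Aum25, Aum23] computed the homology of the space of smooth algebraic hypersurfaces in a range, following work of Vassiliev, Vakil–Wood and Tommasi [Vas94, VW15, Tom14]. His proof uses a finite-dimensional linear system with an algebraic discriminant, which a symplectic manifold does not have.

We prove a counterpart of Aumonier's theorem on all closed integral symplectic manifolds. It extends the theorems of Donaldson and Auroux from $H_0$ to every homological degree.

**Symplectic Hypersurfaces:** Let $(X,\omega)$ be closed, connected and of dimension $2n$. Let $L$ be a hermitian line bundle with a connection of curvature $-i\omega$, and put $\lambda=c_1(L)$. For $A\in H^2(X;\mathbb Z)$, let $\mathcal S(X,A)$ be the space of closed symplectic submanifolds of codimension two that are Poincaré dual to $A$, with the $C^\infty$-topology.

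Choose a compatible almost complex structure. A section of $\mathbb P(\mathbb C\oplus T^*X)$ is a line subbundle of $\mathbb C\oplus T^*X$. Let $\mathcal F(X,A)$ be the space of continuous sections for which this subbundle has Chern class $-A$. A point of $\mathbb P(\mathbb C\oplus T_x^*X)$ is a complex affine hyperplane of $T_xX$ or the empty set, so this is the natural target for scanning. The scanning map is defined in Section 6.

**Theorem 1.1.** *Fix $A$ and $N$. For all sufficiently large $k$ and all $i\le N$, the scanning map*
$$H_i(\mathcal S(X,A+k\lambda);\mathbb Z)\longrightarrow H_i(\mathcal F(X,A+k\lambda);\mathbb Z)$$
*is split surjective. The classes represented by families of Donaldson hypersurfaces form a subgroup which maps isomorphically onto the target.*

Theorem 6.2 is the precise version. There is no assumption on $\pi_1(X)$, and Remark 6.3 removes the integrality assumption. In dimension four we obtain the following.

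**Corollary 1.2.** *Let $\dim X=4$ and $b_1(X)=0$, and put $A_k=A+k\lambda$. For large $k$, the group $H_1(\mathcal S(X,A_k))$ has a cyclic direct summand of order $3A_k^2-2c_1(X)\cdot A_k+\chi(X)$. The Betti numbers of $\mathcal S(X,A_k)$ are at least the coefficients of $(1+t^3)^{b_2(X)}(1+t^5)$.*

**Asymptotically Holomorphic Sections:** Let $E$ be a hermitian vector bundle with connection, and fix an algebraic set $\mathfrak T$ of forbidden jets of complex codimension at least $n+1$ (Definition 2.1). Let $\mathcal D_k(K)$ be the space of sections of $E\otimes L^k$ that are asymptotically holomorphic with constant $K$ and whose jets stay at distance more than $1/K$ from $\mathfrak T$. Let $\Gamma_k$ be the space of all continuous sections of the jet bundle that avoid $\mathfrak T$. Our main result is:

**Theorem 1.3.** *For every $N$ there is $K_0$ with the following property. For each $K\ge K_0$ there is $K'\ge K$ such that, for all large $k$ and all $i\le N$, the jet map*
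$$H_i(\mathcal D_k(K);\mathbb Z)\longrightarrow H_i(\Gamma_k;\mathbb Z)$$
*is surjective and its kernel maps to zero in $H_i(\mathcal D_k(K');\mathbb Z)$.*

Thus the image of $H_i(\mathcal D_k(K))$ in $H_i(\mathcal D_k(K'))$ is isomorphic to $H_i(\Gamma_k)$. Such a change of constants already occurs in Auroux's uniqueness theorem. Theorem 1.3 covers Donaldson submanifolds of any codimension and the transversality conditions for Lefschetz pencils. It also holds for bundles of symplectic manifolds (Theorem 5.4).

We do not determine the kernel of the map in Theorem 1.1. In degree zero, that is the symplectic isotopy problem. Our lower bounds on $k$ are not effective.

**Overview:** Section 2 introduces the spaces and their local models, and Section 3 the homological tools. Section 4 contains the main new estimate: a family with any number of parameters can be perturbed so that each member is uniformly transverse outside a number of balls that is independent of $k$. Section 5 uses this to reduce Theorem 1.3 to boundedly many balls, where Aumonier's theorem applies. Section 6 passes from sections to submanifolds.

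Peak sections and the iteration in Section 4 are Donaldson's. Lemma 4.1 is a variant of the argument in [Aur02], and the use of holomorphic limits is close to [Moh16]. The tower in Section 3 is modelled on the calculus of Goodwillie and Weiss [Goo92, Wei99]. Scanning by means of jets is taken from [Aum23, AC23].

## 2. Spaces of Sections and Jet Conditions

This section fixes the definitions and reduces local questions to holomorphic maps on $\mathbb C^n$.

### 2.1. Jet conditions

Let $J$ be a compatible almost complex structure and $E$ a hermitian bundle of rank $m$ with a unitary connection. These **auxiliary data** may vary in a $C^\infty$-compact family. All constants, and the meaning of "large $k$", are uniform over that family. Norms and distances $d_k$ refer to the metric $k\omega(\cdot,J\cdot)$, and $B(x,\rho)$ denotes a closed ball.

Fix $r\ge0$, and let $V$ be the space of polynomial maps $\mathbb C^n\to\mathbb C^m$ of degree at most $r$.

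**Definition 2.1.** A **jet condition** is a non-empty closed complex algebraic subset $\mathfrak T\subset V$ of codimension at least $n+1$. It is required to be invariant under $U(n)\times U(m)$ and under truncated multiplication by scalar polynomials with non-zero constant term.

**Example 2.2.** For $r=1$ and $m\le n$, take the jets $f$ with $f(0)=0$ and $df(0)$ not surjective. Avoiding them means being transverse to zero. For $m=1$ this gives $\mathfrak T=\{0\}$.

For $r=m=2$, add the jets for which $f(0)\ne0$ and $[f_0:f_1]$ has a degenerate critical point at $0$. This is the condition underlying Lefschetz pencils [Don99].

The **jet** of a section $s$ of $E\otimes L^k$ at $y$ is the polynomial
$$js(y)\colon v\longmapsto\sum_{a\le r}\tfrac1{a!}\nabla^as(v,\dots,v),\qquad v\in T_y^{1,0}X.$$
It is a section of a bundle with fibre $V$ and structure group $U(n)\times U(m)$, so $\mathfrak T$ makes sense in each fibre. Put
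$$\|s\|=\max\Big\{\max_{a\le r+1}\sup|\nabla^as|,\ \ k^{1/2}\max_{a\le r}\sup|\nabla^a\bar\partial s|\Big\}.$$
Choose an invariant hermitian norm on $V$, scaled so that $|js|\le\|s\|$. Set $\tau_s(y)=\operatorname{dist}(js(y),\mathfrak T)$. Then $|\tau_s-\tau_{s'}|\le\|s-s'\|$.

**Definition 2.3.** $\mathcal D_k(K)$ is the space of smooth sections with $\|s\|<K$ and $\tau_s>1/K$ everywhere. $\Gamma_k$ is the space of continuous sections of the jet bundle that avoid $\mathfrak T$.

### 2.2. Local models

For $x\in X$, let $\varphi_x$ be a Darboux chart for $k\omega$ that is centred at $x$ and complex linear at the origin. We obtain these charts by rescaling a bounded family of Darboux charts for $\omega$. Trivialize $E$ by radial parallel transport. Trivialize $L^k$ so that its connection is $d+\frac14\sum(z_i\,d\bar z_i-\bar z_i\,dz_i)$. Trivialize the jet bundle by applying Gram–Schmidt to the coordinate frame.

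A polynomial map $f\colon\mathbb C^n\to\mathbb C^m$ defines the **peak section**
$$\sigma_xf=\beta(k^{-1/6}z)\,f(z)\exp(-|z|^2/4),$$
where $\beta$ is a fixed cut-off function equal to $1$ near $0$.

Let $\Delta_R$ be the closed polydisc of radius $R$, and let $j^rf(z)\in V$ denote the Taylor polynomial of $f$ at $z$. Let $G_z\colon V\to V$ be truncated multiplication by $v\mapsto\exp(-|z|^2/4-\bar z\cdot v/2)$. It preserves $\mathfrak T$, so for $z\in\Delta_R$ it changes distances to $\mathfrak T$ by a bounded factor.

**Lemma 2.4.** *Given $R\geq 1$ and $d$, there are a constant $C$ and a sequence $\varepsilon_k\to0$ such that the following hold for large $k$, all $x$, and all polynomials $f$ of degree at most $d$.*

(i) *At a point $y$, each quantity in the definition of $\|\sigma_xf\|$ is at most $C|f|\exp(-d_k(x,y)^2/5)$.*

(ii) *There is a linear map $h_x$ from sections to holomorphic maps on the interior of $\Delta_{4R}$, with $h_x\sigma_xf=f$. The coefficient of $z^\alpha$ in $h_xs$ has norm at most $C\|s\|(4R)^{-|\alpha|}$, and*
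$$|js(\varphi_x(z))-G_z\,j^r(h_xs)(z)|\le\varepsilon_k\|s\|\qquad(z\in\Delta_R).$$

*Proof.* Part (i) is the peak section estimate of [Don96, Proposition 11]; see also [Aur01, Lemma 2.3]. The section $f\exp(-|z|^2/4)$ is holomorphic for the flat model. The actual structures differ from the flat ones by $O(k^{-1/2}(1+|z|))$, together with their derivatives. The Gaussian absorbs polynomial factors and the derivatives of the cut-off.

For (ii), write $s=s_x\exp(-|z|^2/4)$ in the chart. Let $h_xs$ be the Cauchy integral of $s_x$ over the torus $|z_i|=4R$. This gives the coefficient bound and $h_x\sigma_xf=f$.

If $\|s\|\le1$, then $s_x$ is bounded in $C^{r+1}(\Delta_{4R})$, and $\bar\partial s_x\to0$ uniformly as $k\to\infty$. By Arzelà–Ascoli, any sequence of such $s_x$ with $k\to\infty$ subconverges in $C^r$ to a map that is holomorphic in the interior, and so equals its Cauchy integral. Hence $s_x-h_xs\to0$ in $C^r(\Delta_R)$, uniformly in $s$ and $x$. Finally, in the flat model the covariant derivative along $\partial/\partial z_i$ acts on $s_x$ as $\partial/\partial z_i-\bar z_i/2$. This produces $G_z$. ∎

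We also need several charts at once. Consider a sequence with $k\to\infty$ of subsets $S\subset X$ of fixed finite cardinality. After passing to a subsequence, there are centres $x_1,\dots,x_l\in S$ whose mutual distances tend to infinity, such that each $x\in S$ has convergent coordinates in the chart of one centre. We call such a sequence **clustered**.

The limits are points $z_x$ in $\Omega=\bigsqcup_{a=1}^l\mathbb C^n$. Choose $R$ so that the union of the $l$ polydiscs, again called $\Delta_R$, contains every $B(z_x,3)$. Write $\varphi$ and $h$ for the combined maps. For a polynomial $f=(f_a)$ on $\Omega$, put $\sigma f=\sum\sigma_{x_a}f_a$. For $f$ of bounded degree, Lemma 2.4 gives $\|\sigma f\|\le C|f|$ and, on $\Delta_R$,
$$js\circ\varphi=G\,j^r(hs)+o(1)\|s\|,\qquad j(\sigma f)\circ\varphi=G\,j^rf+o(1)|f|.\tag{2.1}$$
For $\rho'<\rho<\rho''\le3$ we eventually have
$$\varphi(B(z_x,\rho'))\subset B(x,\rho)\subset\varphi(B(z_x,\rho'')).\tag{2.2}$$

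The input from algebraic geometry is the following.

**Theorem 2.5** ([Aum25, Theorem 2.13]). *Let $\mathcal E$ be an $((N+1)(r+1)-1)$-jet ample vector bundle on a smooth complex projective variety of dimension $n$. Let $\mathfrak U\subset J^r\mathcal E$ be a closed real semi-algebraic subset of real codimension at least $2n+2$. Then the jet map, from holomorphic sections whose jets avoid $\mathfrak U$ to continuous sections of $J^r\mathcal E$ avoiding $\mathfrak U$, is an integral homology isomorphism in degrees less than $N$.*

**Corollary 2.6.** *Let $Z\subset\Omega$ be a finite union of closed balls. Let $\mathcal P^d(Z)$ be the space of polynomial maps $f\colon\Omega\to\mathbb C^m$ of degree at most $d$ with $j^rf(z)\notin\mathfrak T$ for all $z\in Z$. For fixed $i$ and large $d$, the map*
$$j^r\colon\mathcal P^d(Z)\to\operatorname{Map}(Z,V\setminus\mathfrak T)$$
*is an isomorphism on $H_i$, and these groups are finitely generated.*

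*Proof.* By the Künneth theorem we may assume $\Omega=\mathbb C^n$. Apply Theorem 2.5 to the $d$-jet ample bundle $\mathcal O(d)^{\oplus m}$ on $\mathbb{CP}^n$, with $\mathfrak U=Z\times\mathfrak T$ in the standard affine trivialization. Restriction of continuous sections to $Z$ is a fibration with convex fibres, which identifies the target. Finite generation holds because $\mathcal P^d(Z)$ is semi-algebraic. ∎

## 3. Null Systems and Towers of Chain Complexes

We first introduce language that keeps track of the constants.

A **system** consists of a set of *cases*, each with a value of $k$, and for each case a direct system of abelian groups $M(K)$, $K\ge1$. In our applications a case specifies $k$, the auxiliary data, and possibly some finite subsets of $X$.

**Definition 3.1.** A system is **null** if for every $K$ there is $K'\geq K$ such that $M(K)\to M(K')$ is zero in all cases with $k$ sufficiently large.

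We will use three properties.

- Subsystems, quotients and extensions of null systems are null. So a system of chain complexes has null $H_i$ if it has a natural filtration of bounded length whose quotients have null $H_i$.
- If the cases of a null system involve an extra index, then summing over that index gives a null system. The number of summands need not be bounded.
- A system is null if, for each $K$, every sequence of cases with $k\to\infty$ has a subsequence along which $M(K)\to M(K')$ vanishes for some fixed $K'$. Indeed, if nullity fails at $K$, choose the $\nu$-th case with $k\ge\nu$ and $M(K)\to M(K+\nu)$ non-zero.

Now let $Y$ be a space with finitely many open subsets $O_x$, $x\in I$. Put $O_S=\bigcap_{x\in S}O_x$ and $O_\emptyset=Y$. Define
$$\operatorname{Tot}_q(Y)=\operatorname*{holim}_{|S|\le q}C_*(O_S).$$
Explicitly, this is the total complex with one summand $C_*(O_{S_0})[-p]$ for each chain $S_0\subsetneq\dots\subsetneq S_p$ with $|S_p|\le q$. Here $[-p]$ lowers degrees by $p$. Filtering by $p$ gives a natural filtration with $q+1$ quotients.

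**Lemma 3.2.** *Suppose that $H_i(Y,\bigcup_{x\in S}O_x)=0$ whenever $|S|>q$ and $i<2|S|$. Then the cone of $C_*(O_I)\to\operatorname{Tot}_q(Y)$ has no homology in degrees at most $q+1$.*

*Proof.* The diagram over all subsets has the initial term $C_*(O_I)$, so $C_*(O_I)\simeq\operatorname{Tot}_{|I|}$. The kernel of the surjection $\operatorname{Tot}_\mu\to\operatorname{Tot}_{\mu-1}$ is the sum, over $|S|=\mu$, of the total fibres of the cubes $(C_*(O_{S'}))_{S'\subset S}$. The total fibre of such a cube is its total cofibre shifted down by $\mu$. By Mayer–Vietoris, the total cofibre is $C_*(Y,\bigcup_{x\in S}O_x)$. So for $\mu>q$ the kernel has homology only in degrees at least $\mu\ge q+1$. ∎

## 4. Transversality in Families

This section proves two perturbation results. The first bounds the number of balls on which transversality fails. The second says that failure on $\mu$ given disjoint balls has codimension $2\mu$. Neither assumes any bound on how fast the family varies.

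### 4.1. Bounding the number of defects

**Lemma 4.1.** *For every $K$ there are $a\ge1$ and $\delta_0>0$ such that the following holds for each $\delta\in(0,\delta_0]$ and all $k$ large in terms of $\delta$. If $\|s\|\le K$ and $x\in X$, then there is $w\in V$ with $|w|\le\delta$ and*
$$\tau_{s+\sigma_xw}\ge\delta\,(\log1/\delta)^{-a}\quad\text{on }B(x,2).$$

*Proof.* Use Lemma 2.4 with $R=3$. Some Taylor polynomial $f$ of $h_xs$, of degree $d\le C\log(1/\delta)$, satisfies $|j^r(h_xs-f)|\le\delta^2$ on $\Delta_3$. Let $\Theta_z\colon V\to V$ be the translation operator $w\mapsto j^rw(z)$. Define
$$\gamma\colon\mathbb C^n\times\mathfrak T\to V,\qquad\gamma(z,t)=\Theta_{-z}(t-j^rf(z)).$$
This is a polynomial map of degree at most $d'=d+r+1$.

Let $\nu=\dim V$. The algebraic set $\mathbb C^n\times\mathfrak T$ has dimension at most $\nu-1$. Hence polynomials of degree at most $bd'$ restrict to a space of functions on it of dimension at most $C(bd')^{\nu-1}$. Polynomials of degree at most $b$ on $V$ form a space of dimension at least $b^\nu/\nu!$. So for some $b\le C'(d')^{\nu-1}$ there is a non-zero polynomial $\Pi$ of degree at most $b$ with $\Pi\circ\gamma=0$.

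Let $w$ maximize $|\Pi|$ on the ball $|w|\le\delta$. The maximum principle on complex lines through $0$ gives $|\Pi(w')|\le(|w'|/\delta)^b|\Pi(w)|$ for $|w'|\ge\delta$. Thus $|\Pi|\le3|\Pi(w)|$ on the ball of radius $\delta/b$ about $w$. By the Schwarz lemma, $\Pi$ has no zero at distance less than $\delta/(4b)$ from $w$.

Since $j^r(f+w)(z)-t=\Theta_z(w-\gamma(z,t))$, the jet of $f+w$ has distance at least $c\delta/b$ from $\mathfrak T$ on $\Delta_3$. By Lemma 2.4,
$$\tau_{s+\sigma_xw}\ge c'\delta/b-C\delta^2-o(1)\quad\text{on }B(x,2).$$
As $b$ is bounded by a power of $\log(1/\delta)$, the lemma follows. ∎

For each $k$ and each choice of auxiliary data, fix a maximal $1$-separated set $I\subset X$. The balls $B(x,1)$, $x\in I$, cover $X$. By volume comparison, a ball of radius $D\ge1$ contains at most $C_0D^{2n}$ points of $I$. So $I$ can be partitioned into at most $C_0D^{2n}$ sets that are $D$-separated.

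Summing the Gaussians in Lemma 2.4(i) gives a constant $C_1\ge1$ with the following property. If $I'\subset I$ is $D$-separated and $w_x\in V$ satisfy $|w_x|\le\delta$, then
$$\Big\|\sum_{x\in I'}\sigma_xw_x\Big\|\le C_1\delta,\qquad\Big|j\sum_{y\in I'\setminus\{x\}}\sigma_yw_y\Big|\le C_1\delta\exp(-D^2/6)\ \text{ on }B(x,2),\ x\in I'.\tag{4.1}$$

**Proposition 4.2.** *For all $K$ and $\delta>0$ there are $\eta>0$ and $M$ such that the following holds for large $k$. Let $P$ be any finite simplicial complex, of dimension $p$, and let $(s_t)_{t\in P}$ be a continuous family with $\|s_t\|<K$. Then there is a continuous family $(s'_t)$ with $\|s'_t-s_t\|\le\delta$ such that, for each $t$, we have $\tau_{s'_t}\ge\eta$ on $B(x,2)$ for all but at most $pM$ points $x\in I$.*

*Proof.* We first choose constants. Assume $\delta\le1$, and take $a$ and $\delta_0$ from Lemma 4.1 for $K+1$. Starting from some $\delta_1\le\min(\delta_0,\delta/(2C_1))$, define
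$$u_c=\log(1/\delta_c),\qquad\eta_c=\delta_cu_c^{-a},\qquad\delta_{c+1}=\eta_c/(8C_1).$$
Take $\delta_1$ so small that $u_1\ge1$ and $a\log u+\log(8C_1)\le\sqrt u$ for all $u\ge u_1$. Then $u_{c+1}\le u_c+\sqrt{u_c}$, so $\sqrt{u_{c+1}}\le\sqrt{u_c}+\frac12$.

For $c\le C_0D^{2n}$, the number $u_c^a$ is therefore bounded by a polynomial in $D$. Fix $D$ so large that
$$4C_1u_c^a\le\exp(D^2/6)\quad\text{for all }c\le M:=\lfloor C_0D^{2n}\rfloor.$$
Partition $I$ into $D$-separated sets $I'_1,\dots,I'_M$, some possibly empty. We perturb in $M$ steps.

At step $c$, write $s_t$ for the current family; its norm is at most $K+1$. Subdivide $P$ so that $\|s_t-s_v\|\le\eta_c/4$ whenever $t$ lies in the star of a vertex $v$. For each vertex $v$ and each $x\in I'_c$, choose $w_{x,v}$ by applying Lemma 4.1 to $s_v$, $x$ and $\delta_c$.

We interpolate these choices so that few of them are changing at any given $t$. Order the vertices. For $t\in P$, divide $[0,1]$ into consecutive intervals $\Lambda_v(t)$ whose lengths are the barycentric coordinates of $t$. Independently, divide $[0,1]$ into fixed intervals $\Lambda'_x$ of equal length, one for each $x\in I'_c$. Put
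$$w_x(t)=\sum_v\frac{|\Lambda'_x\cap\Lambda_v(t)|}{|\Lambda'_x|}\,w_{x,v}.$$
This is continuous in $t$ and has norm at most $\delta_c$. At most $p+1$ of the intervals $\Lambda_v(t)$ have positive length, so at most $p$ of their endpoints lie in $(0,1)$. Hence for all but at most $p$ points $x$, we have $w_x(t)=w_{x,v}$ for a vertex $v$ whose star contains $t$.

Add $\sum_{x\in I'_c}\sigma_xw_x(t)$ to $s_t$. For each non-exceptional $x$, the new section satisfies, by (4.1),
$$\tau\ge\eta_c-\eta_c/4-C_1\delta_c\exp(-D^2/6)\ge\eta_c/2\quad\text{on }B(x,2).$$
All later steps together have norm at most $2C_1\delta_{c+1}=\eta_c/4$. The total perturbation has norm at most $2C_1\delta_1\le\delta$. So we may take $\eta=\eta_M/4$. ∎

### 4.2. The codimension of simultaneous defects

**Lemma 4.3.** *Let $\mathcal K$ be a compact metric space, $W$ a finite-dimensional vector space, and $\theta\colon\mathcal K\times W\to\mathbb R$ continuous. Suppose that the sets $\{w:\theta(h,w)>0\}$ are non-empty and $(p-1)$-connected, and lie in a common bounded set. Then there is $\eta>0$ such that every map $t\mapsto h_t$ from a finite complex of dimension at most $p$ to $\mathcal K$ admits a continuous map $t\mapsto w_t$ with $\theta(h_t,w_t)\ge\eta$.*

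*Proof.* Put $W(h,\eta)=\{w:\theta(h,w)\ge\eta\}$. By compactness, these sets are all non-empty for some $\eta>0$. We claim that for each $\eta>0$ there is $\eta'>0$ such that, for every $h$, spheres of dimension less than $p$ in $W(h,\eta)$ bound discs in $W(h,\eta')$.

Fix $h_0$. The compact set $W(h_0,\eta/2)$ lies in a finite polyhedron inside the open set $\{\theta(h_0,\cdot)>0\}$. The $(p-1)$-skeleton of this polyhedron is null-homotopic in that open set. So all spheres of dimension less than $p$ in $W(h_0,\eta/2)$ bound discs in one compact set, on which $\theta(h_0,\cdot)\ge2\eta'$ for some $\eta'>0$. This proves the claim for $h$ near $h_0$, and hence for all $h$ by compactness.

Now construct $w$ over the skeleta of a fine subdivision. Suppose that $\theta(h_t,w_t)\ge\eta_i$ on the $i$-skeleton. On the boundary of an $(i+1)$-simplex with barycentre $b$, the map $w$ takes values in $W(h_b,\eta_i/2)$. Extend it into $W(h_b,\eta')$ by the claim. Then $\theta(h_t,w_t)\ge\eta_{i+1}:=\min(\eta_i,\eta'/2)$ on this simplex. The numbers $\eta_i$ do not depend on the complex, so the subdivision can be chosen fine enough in advance. ∎

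**Proposition 4.4.** *For all $K$, $\delta>0$ and $\mu\ge1$ there is $\eta>0$ such that the following holds for large $k$. Let $S\subset X$ be a $5$-separated set of $\mu$ points. Let $(s_t)$ be a continuous family with $\|s_t\|<K$, parametrized by a finite complex of dimension less than $2\mu$. Then there is a continuous family $(s'_t)$ with $\|s'_t-s_t\|\le\delta$ such that, for each $t$, we have $\tau_{s'_t}\ge\eta$ on $B(x,2)$ for at least one $x\in S$.*

*Proof.* Otherwise there is a sequence of counterexamples with $k\to\infty$ and $\eta\to0$. We may assume it is clustered. By Lemma 2.4(ii), the maps $hs$ with $\|s\|<K$ lie in a fixed compact set $\mathcal K$ of holomorphic maps.

Let $W$ be the space of polynomial maps $\Omega\to\mathbb C^m$ of degree at most $\mu(r+1)$. Its elements realize arbitrary $r$-jets at any $\mu$ distinct points. Choose $\delta'>0$ so that $\|\sigma w\|\le\delta$ for $|w|\le\delta'$, and put
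$$\theta(h,w)=\min\Big\{\delta'-|w|,\ \max_{x\in S}\ \min_{z\in B(z_x,2.2)}\operatorname{dist}\big(j^r(h+w)(z),\mathfrak T\big)\Big\}.$$

The open balls of radius $2.4$ about the $z_x$ are disjoint. On the product of these balls with $W$, the map
$$((\zeta_x)_x,w)\longmapsto\big(j^r(h+w)(\zeta_x)\big)_x\in V^S$$
is a holomorphic submersion. The preimage of $\mathfrak T^S$ therefore has complex dimension at most $\dim W-\mu$. So $\{\theta(h,\cdot)>0\}$ is an open ball minus a closed set that is covered by countably many smooth images of manifolds of real dimension at most $\dim_{\mathbb R}W-2\mu$. By general position it is non-empty and $(2\mu-2)$-connected.

Apply Lemma 4.3 to $h_t=hs_t$, and put $s'_t=s_t+\sigma w_t$. By (2.1) and (2.2), the conclusion eventually holds with a fixed positive $\eta$. This is a contradiction. ∎

## 5. Proving the Homological h-Principle

We interpolate between no transversality condition and the full one. Partition $I$ into $5$-separated sets $I_1,\dots,I_{c_0}$, with $c_0$ independent of $k$. For $T\subset I$ put
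$$B_T(K)=\bigcup_{x\in T}B(x,1+1/K),\qquad U_T(K)=\{s:\|s\|<K,\ \tau_s>1/K\text{ on }B_T(K)\}.$$
Let $\Gamma_T(K)$ be the space of continuous sections of the jet bundle over $X$ that avoid $\mathfrak T$ on $B_T(K)$.

Both kinds of spaces grow with $K$ and turn unions of index sets into intersections. The jet map sends $U_T(K)$ to $\Gamma_T(K)$. For $T=I$ it is the map $\mathcal D_k(K)\to\Gamma_k$. Let $R_T(K)$ be the cone of the induced chain map.

### 5.1. Boundedly many balls

**Proposition 5.1.** *For fixed $\mu$ and $i$, the system $H_i(R_S)$, taken over all $S\subset I$ with $|S|\le\mu$, is null.*

*Proof.* It suffices to show that the kernel and cokernel of $j_*$ are null in each degree, and we may check this along a clustered sequence. Fix $K$ and $\rho\in(1,1+1/K)$. Put $Z=\bigcup_{x\in S}B(z_x,\rho)$ and $\mathcal M=\operatorname{Map}(Z,V\setminus\mathfrak T)$. We only use $K'$ with $1+1/K'<\rho$. By (2.2), eventually
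$$B_S(K')\subset\varphi(\operatorname{int}Z)\subset\varphi(Z)\subset B_S(K).$$

Define $\operatorname{res}\colon\Gamma_S(K)\to\mathcal M$ by $\xi\mapsto G^{-1}(\xi\circ\varphi)$. Define $\operatorname{ext}\colon\mathcal M\to\Gamma_S(K')$ by applying $G$, transporting by $\varphi$, and cutting off outside $B_S(K')$. The composite $\operatorname{ext}\circ\operatorname{res}$ does not change a section over $B_S(K')$, so it is linearly homotopic to the inclusion.

*The cokernel.* By Corollary 2.6, there is a compact set $Q\subset\mathcal P^d(Z)$ such that $H_i(Q)\to H_i(\mathcal M)$ is onto. By (2.1), for a suitable $K'$ depending on $Q$, eventually $\sigma(Q)\subset U_S(K')$, and $j\circ\sigma$ is linearly homotopic to $\operatorname{ext}\circ j^r$ on $Q$. Hence the image of $H_i(\Gamma_S(K))$ in $H_i(\Gamma_S(K'))$ lies in the image of $j_*$.

*The kernel.* Let $\pi s$ be the Taylor polynomial of $hs$ of degree $d$. Choose $d$ so large that Corollary 2.6 applies and that $|Gj^r(hs-\pi s)|\le1/(8K)$ on $\Delta_R$ whenever $\|s\|<K$. By (2.1), for $s\in U_S(K)$ the three jets
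$$js\circ\varphi,\qquad G\,j^r(\pi s),\qquad j(\sigma\pi s)\circ\varphi$$
are eventually within $1/(2K)$ of each other on $Z$. The first has distance more than $1/K$ from $\mathfrak T$. This has three consequences:

- $\pi$ maps $U_S(K)$ into a fixed finite polyhedron $Q\subset\mathcal P^d(Z)$.
- $j^r\circ\pi$ is linearly homotopic to $\operatorname{res}\circ j$.
- For large $K'$, the map $\sigma\circ\pi$ is linearly homotopic to the inclusion $U_S(K)\subset U_S(K')$.

The kernel of $H_i(Q)\to H_i(\mathcal P^d(Z))$ is finitely generated, so it dies in a larger compact set $Q'\subset\mathcal P^d(Z)$. Enlarge $K'$ so that eventually $\sigma(Q')\subset U_S(K')$.

Now let $u\in H_i(U_S(K))$ satisfy $j_*u=0$. By Corollary 2.6, $\pi_*u$ vanishes in $\mathcal P^d(Z)$, and hence in $Q'$. So the image $\sigma_*\pi_*u$ of $u$ in $H_i(U_S(K'))$ is zero. ∎

### 5.2. From boundedly many balls to all balls

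Fix $c$. Call $x\in I_c$ a **defect** of $s$ at level $K$ if $s\notin U_{\{x\}}(K)$. Let $U_T^q(K)\subset U_T(K)$ be the open subset of sections with at most $q$ defects.

**Proposition 5.2.** *For fixed $q$ and $i\le2q+1$, the system $H_i(U_T,U_T^q)$, taken over all $T\subset I$, is null.*

*Proof.* We use Propositions 4.2 and 4.4 with $\delta=1/(2K)$. Along the straight line from $s_t$ to $s'_t$, a section that starts in any $U_S(K)$ stays in $U_S(2K)$. These straight lines therefore give homotopies of all the pairs below, after increasing $K$. Recall also that a relative homology class of degree $i$ is carried by a map from a finite $i$-dimensional simplicial pair.

First fix $\mu>q$. The complement of $U_T^{\mu-1}$ in $U_T^\mu$ is a disjoint union of closed sets, one for each possible set $S$ of $\mu$ defects. Put $T_S=T\cup(I_c\setminus S)$. The open set $U_{T_S}\subset U_T^\mu$ contains the piece belonging to $S$ and meets no other piece. By excision, the inclusions induce an isomorphism, natural in $K$,
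$$\bigoplus_{S\subset I_c,\ |S|=\mu}H_i\Big(U_{T_S},\ \bigcup_{x\in S}U_{T_S\cup\{x\}}\Big)\cong H_i(U_T^\mu,U_T^{\mu-1}).$$
Since $i<2\mu$, Proposition 4.4 deforms any relative cycle on the left into the subspace, at a level depending only on $K$ and $\mu$. So the left side is null. By the exact sequences of triples, $H_i(U_T^\mu,U_T^q)$ is null for each fixed $\mu\geq q$.

Now fix $K$. Proposition 4.2 gives $\mu\ge q$ and $K_1$, independent of $k$ and $T$, such that the image of $H_i(U_T(K),U_T^q(K))$ at level $K_1$ comes from $H_i(U_T^\mu(K_1),U_T^q(K_1))$. By the previous paragraph, that group dies at a level $K_2$ independent of $k$ and $T$. ∎

**Theorem 5.3.** *For every $i$, the kernel and cokernel of $j_*\colon H_i(\mathcal D_k(K))\to H_i(\Gamma_k)$ are null systems.*

*Proof.* We prove the following statement by induction on $c$. For all $\mu$ and $i$, the system $H_i(R_T)$ is null when taken over the sets
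$$T=I_1\cup\dots\cup I_c\cup S,\qquad|S|\le\mu.$$
The case $c=0$ is Proposition 5.1, and the case $c=c_0$ gives the theorem.

For the inductive step, let $T=I_1\cup\dots\cup I_{c-1}\cup S$ and fix $q\ge i$. Apply Section 3 to the open subsets $U_{T\cup\{x\}}\subset U_T$ and $\Gamma_{T\cup\{x\}}\subset\Gamma_T$, indexed by $x\in I_c$. This gives a commutative square
$$\begin{array}{ccc}C_*(U_{T\cup I_c})&\longrightarrow&\operatorname{Tot}_q(U_T)\\ \downarrow&&\downarrow\\ C_*(\Gamma_{T\cup I_c})&\longrightarrow&\operatorname{Tot}_q(\Gamma_T).\end{array}$$

*The right map.* Its cone has a filtration with $q+1$ quotients. Each is a sum of shifts of complexes $R_{T\cup S'}$ with $|S'|\le q$. By the inductive hypothesis for $\mu+q$, its homology is null in every degree.

*The top map.* It factors through $\operatorname{Tot}_q(U_T^q)$, formed by intersecting all the open sets with $U_T^q$. Any $q+1$ of these open sets cover $U_T^q$. So by Lemma 3.2, the cone of the first factor has no homology in degrees at most $q+1$.

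The cone of $\operatorname{Tot}_q(U_T^q)\to\operatorname{Tot}_q(U_T)$ has a filtration whose $q+1$ quotients are sums of complexes
$$C_*(U_{T\cup S'},U^q_{T\cup S'})[-p],\qquad p\le q.$$
By Proposition 5.2 their homology is null in degrees at most $2q+1-p$. So the cone of the top map has null homology in degrees at most $q+1$.

*The bottom map.* Let $S'\subset I_c$, and let $(\xi_t)_{t\in P}$ be a family in $\Gamma_T$ with $\dim P<2|S'|$. After a small homotopy it is piecewise smooth. Trivialize the jet bundle near the disjoint balls $B(x,2)$, $x\in S'$, and perturb by an independent constant near each ball. The tuples of constants for which some $\xi_t$ meets $\mathfrak T$ over every ball form a piecewise smooth image of
$$P\times\prod_{x\in S'}\big(B(x,2)\times\mathfrak T\big).$$
This has smaller dimension than $V^{S'}$, so arbitrarily small constants avoid it. Thus the hypothesis of Lemma 3.2 holds, and the cone of the bottom map has no homology in degrees at most $q+1$.

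It follows that the cone $R_{T\cup I_c}$ of the left map has null homology in degrees at most $q$. ∎

*Proof of Theorem 1.3.* The space $\Gamma_k$ does not depend on $K$, so the transition maps between the cokernels are surjective. Nullity therefore means that the cokernel vanishes for some $K_0$ and all large $k$, and then for all $K\geq K_0$. The assertion about the kernel is the definition of nullity. ∎

### 5.3. Bundles of symplectic manifolds

A **family** over a finite complex $B$ consists of the following data. The first is a bundle with fibre $(X,L)$, whose structure group consists of the unitary, connection-preserving automorphisms of $L$ covering symplectomorphisms. The second is a choice of auxiliary data on the fibres, depending continuously on $b\in B$ in the $C^\infty$-topology. Write $\mathcal D_k(B;K)$ and $\Gamma_k(B)$ for the spaces of pairs of a point $b$ and an element of the corresponding space for the fibre over $b$.

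**Theorem 5.4.** *Theorem 1.3 holds for the jet map $\mathcal D_k(B;K)\to\Gamma_k(B)$.*

*Proof.* In finitely many local trivializations, the auxiliary data form a compact family on $X$. For fixed $k$, the norms and jet operators vary continuously with $b$. So we can subdivide $B$, depending on $k$, until the following holds over the open star $O$ of each simplex, with barycentre $b$. The norms differ from the norm at $b$ by a factor at most $1+1/k$. Under a unitary identification of the jet bundles, the jets of $s$ differ from its jet at $b$ by at most $\|s\|/k$.

For fixed $K$ and large $k$ we then have
$$O\times\mathcal D_k(b;K)\subset\mathcal D_k(O;2K),\qquad\mathcal D_k(O;K)\subset O\times\mathcal D_k(b;2K).$$
These inclusions commute, up to linear homotopy, with the jet maps to $\Gamma_k(O)\cong O\times\Gamma_k(b)$. By Theorem 5.3, the cone of the jet map over $O$ has null homology, as a system taken over all simplices.

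The Mayer–Vietoris resolution for the cover by open stars of vertices filters the cone over $B$. It has $\dim B+1$ quotients, each a sum of shifts of these local cones. So the cone over $B$ has null homology, and we conclude as before. ∎

## 6. Stable Homology for Symplectic Hypersurfaces

In this last section we take $m=r=1$ and $\mathfrak T=\{0\}$, and deduce the results on submanifolds.

### 6.1. The scanning map

Let $F$ be a line bundle with $c_1(F)=A$. Let $\mathcal Z(F)$ be the space of sections with $|\partial s|>|\bar\partial s|$ at every zero.

For a real linear map $\ell\colon\mathbb C^n\to\mathbb C$, the Poisson bracket of $\operatorname{Re}\ell$ and $\operatorname{Im}\ell$ is a positive multiple of $|\ell^{1,0}|^2-|\ell^{0,1}|^2$. So $\mathcal Z(F)$ consists of the sections that vanish transversally along a symplectic hypersurface and induce its symplectic co-orientation. In particular it does not depend on $J$. The gauge group $\mathcal G=C^\infty(X,\mathbb C^*)$ acts on it. We write $/\!\!/$ for homotopy orbits.

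**Lemma 6.1.** *Taking zero sets induces a weak equivalence $\mathcal Z(F)/\!\!/\mathcal G\to\mathcal S(X,A)$.*

*Proof.* Every hypersurface dual to $A$ is cut out by a section of $F$, so $\mathcal Z(F)\to\mathcal S(X,A)$ is onto. Hypersurfaces near $\Sigma$ are images of $\Sigma$ under diffeomorphisms near the identity, which can be chosen continuously. These lift to $F$ by parallel transport, so the map is a fibre bundle. It remains to show that the orbit $\mathcal Gs_0\cong\mathcal G$ of a section $s_0$ includes by a weak equivalence into the fibre over its zero set $\Sigma$.

Let $(s_t)$ be a compact family in that fibre. Locally near $\Sigma$ we can write
$$s_t=u_ts_0+v_t\bar s_0+O(|s_0|^2).$$
Here $u_t$ is the complex linear part of $\nabla s_t\circ(\nabla s_0)^{-1}$, pulled back to a tubular neighbourhood. Since this automorphism preserves orientation, $|u_t|>|v_t|$.

Interpolate linearly from $s_t$ to $u_ts_0$, using a cut-off function supported in a thin neighbourhood of $\Sigma$. This preserves transversality and creates no new zeros. It moves the family into $\mathcal Gs_0$, and members of $\mathcal Gs_0$ stay there. ∎

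Let $\Gamma(F)$ be the space of nowhere zero continuous sections of $(\mathbb C\oplus T^*X)\otimes F$. Projectivization $\Gamma(F)\to\mathcal F(X,A)$ is a principal bundle for $C^0(X,\mathbb C^*)\simeq\mathcal G$. Let $\mathcal C$ be the affine space of complex linear connections on $F$. The equivariant map $(\nabla,s)\mapsto(s,\nabla^{1,0}s)$ defines the **scanning map**
$$\mathcal S(X,A)\simeq(\mathcal C\times\mathcal Z(F))/\!\!/\mathcal G\longrightarrow\Gamma(F)/\!\!/\mathcal G\simeq\mathcal F(X,A).$$

### 6.2. The Donaldson summand

Fix $N$ and a line bundle $E$ with $c_1(E)=A$, and put $A_k=A+k\lambda$. Since $B\mathcal G\simeq(S^1)^{b_1(X)}\times\mathbb{CP}^\infty$, there is an $(N+2)$-connected map $B\to B\mathcal G$ from a finite complex. It classifies a family of line bundles on $X$, each isomorphic to $E$. Give them metrics and connections, and keep $J$ fixed.

For fixed $K$ and large $k$, every section in $\mathcal D_k(B;K)$ has $|\partial s|>|\bar\partial s|$ at its zeros. So taking zero sets defines a map $\mathcal D_k(B;K)\to\mathcal S(X,A_k)$.

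**Theorem 6.2.** *Let $K\ge K_0$, with $K_0$ as in Theorem 5.4. For large $k$ and $i\le N$, the image of*
$$H_i(\mathcal D_k(B;K))\longrightarrow H_i(\mathcal S(X,A_k))$$
*is mapped isomorphically onto $H_i(\mathcal F(X,A_k))$ by scanning. Any two choices of $K$, $B$ and auxiliary data give the same image for all large $k$.*

*Proof.* The map $\Gamma_k(B)\to\Gamma(E\otimes L^k)/\!\!/\mathcal G$ is a pullback of $B\to B\mathcal G$. Hence $H_i(\Gamma_k(B))\cong H_i(\mathcal F(X,A_k))$ for $i\le N$. Under this isomorphism, taking zero sets and then scanning is the jet map. By Theorem 5.4 it is surjective. A class in its kernel dies in $\mathcal D_k(B;K')$, and hence in $\mathcal S(X,A_k)$. This proves the first assertion.

Given two choices over $B_0$ and $B_1$, use a mapping cylinder to include both in a finite complex $B$ with an $(N+2)$-connected map to $B\mathcal G$. The auxiliary data extend over $B$, because they form contractible spaces. The maps $H_i(\Gamma_k(B_a))\to H_i(\Gamma_k(B))$ are isomorphisms for $i\le N$.

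Take $K$ large enough for all three families. Every class in $H_i(\mathcal D_k(B;K))$ has the same jet image as a class coming from the choice over $B_a$. By Theorem 5.4, their difference dies in $\mathcal S(X,A_k)$. So the images for $B_0$ and $B_1$ both equal the image for $B$. ∎

This proves Theorem 1.1.

**Remark 6.3.** If $[\omega/2\pi]$ is not integral, choose a nearby form $\omega'$ with $[\omega'/2\pi]$ rational, and an $\omega'$-compatible $J'$ that is tamed by $\omega$. Apply the construction to an integral multiple of $\omega'$. For large $k$ the resulting hypersurfaces are nearly $J'$-complex, so they are symplectic for every form between $\omega$ and $\omega'$. The scanning maps for the two forms are then homotopic on these families. So Theorem 1.1 holds for $\omega$, with $\lambda$ an integral lift of a multiple of $[\omega'/2\pi]$.

The following computation of the summand is as in [Aum25, Aum23], and does not use integrability.

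**Proposition 6.4.** *Let $b_1(X)=0$, and suppose that $d=c_n((\mathbb C\oplus T^*X)\otimes F)[X]$ is non-zero. Then $\pi_1\mathcal F(X,c_1(F))\cong\mathbb Z/d$. The rational cohomology of this space is additively isomorphic to the free graded commutative algebra with $b_{2n+1-i}(X)$ generators in degree $i$, for $2\le i\le2n+1$.*

*Proof.* The space $\Gamma(F)$ is equivalent to the space of sections of an oriented $S^{2n+1}$-bundle. By obstruction theory it is connected with $\pi_1=H^{2n}(X;\mathbb Z)=\mathbb Z$, detected by counting the zeros of an extension over $X\times D^2$. By fibrewise rationalization, it has the rational homotopy type of
$$\operatorname{Map}(X,K(\mathbb Q,2n+1))\simeq\prod_{i=1}^{2n+1}K(H^{2n+1-i}(X;\mathbb Q),i).$$

Since $b_1=0$, there is a fibre sequence $S^1\to\Gamma(F)\to\mathcal F(X,c_1(F))$. The orbit of a section $\xi$ is homotopic to the loop $\zeta\xi+\xi'$, $|\zeta|=1$, where $\xi'$ is a generic section of $\xi^\perp$. The extension to $|\zeta|\le1$ has $c_n(\xi^\perp)[X]=d$ zeros, counted with signs. This gives the fundamental group. As $d\ne0$, the Leray–Hirsch theorem gives the rational cohomology. ∎

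*Proof of Corollary 1.2.* For $n=2$ and $c_1(F)=A_k$, we have $d=3A_k^2-2c_1(X)\cdot A_k+\chi(X)$, which is positive for large $k$. Since $b_3=b_1=0$, there are $b_2$ generators in degree $3$, one in degree $5$, and no others. Apply Theorem 1.1 with $N=3b_2+5$. ∎

Finally, for bundles of symplectic manifolds, all homological obstructions to choosing a hypersurface in every fibre are formal.

**Corollary 6.5.** *Consider a family over $B$ with $E$ of rank one. Fix $i$ and let $k$ be large. For a class in $H_i(B)$ the following are equivalent:*

(i) *It is represented by a cycle over which $E\otimes L^k$ has a continuous family of sections cutting out symplectic hypersurfaces in all fibres, transversally and with the symplectic co-orientation.*

(ii) *It is represented by a cycle over which the fibrewise bundle $(\mathbb C\oplus T^*X)\otimes E\otimes L^k$ has a nowhere zero section.*

*Proof.* Taking jets shows that (i) implies (ii). If (ii) holds, the class lifts to $H_i(\Gamma_k(B))$. By Theorem 5.4 it then lifts to $H_i(\mathcal D_k(B;K_0))$, which gives (i). ∎

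## References

[AC23] Á. J. Alonso and F. Cantero-Morán, *On the scanning map and the space of smooth projective hypersurfaces*, arXiv:2312.03939.

[Aum23] A. Aumonier, *Scanning the moduli of smooth hypersurfaces*, arXiv:2311.07560.

[Aum25] A. Aumonier, *An h-principle for complements of discriminants*, Geom. Topol. 29 (2025), 1441–1488. Numbering as in arXiv:2112.00326.

[Aur97] D. Auroux, *Asymptotically holomorphic families of symplectic submanifolds*, Geom. Funct. Anal. 7 (1997), 971–995.

[Aur01] D. Auroux, *Estimated transversality in symplectic geometry and projective maps*, in: Symplectic Geometry and Mirror Symmetry, World Scientific, 2001; arXiv:math/0010052.

[Aur02] D. Auroux, *A remark about Donaldson's construction of symplectic submanifolds*, J. Symplectic Geom. 1 (2002), 647–658.

[CRW17] F. Cantero and O. Randal-Williams, *Homological stability for spaces of embedded surfaces*, Geom. Topol. 21 (2017), 1387–1467.

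[Don96] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996), 666–705.

[Don99] S. K. Donaldson, *Lefschetz pencils on symplectic manifolds*, J. Differential Geom. 53 (1999), 205–236.

[FS99] R. Fintushel and R. Stern, *Symplectic surfaces in a fixed homology class*, J. Differential Geom. 52 (1999), 203–222.

[Goo92] T. Goodwillie, *Calculus II: Analytic functors*, K-Theory 5 (1992), 295–332.

[Kas18] T. Kastenholz, *Homological stability for spaces of subsurfaces with tangential structure*, arXiv:1812.06781.

[McD75] D. McDuff, *Configuration spaces of positive and negative particles*, Topology 14 (1975), 91–107.

[Moh16] J.-P. Mohsen, *Limit holomorphic sections and Donaldson's construction of symplectic submanifolds*, arXiv:1610.06111.

[Tom14] O. Tommasi, *Stable cohomology of spaces of non-singular hypersurfaces*, Adv. Math. 265 (2014), 428–440.

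[Vas94] V. A. Vassiliev, *Complements of discriminants of smooth maps: topology and applications*, Amer. Math. Soc., 1994.

[VW15] R. Vakil and M. M. Wood, *Discriminants in the Grothendieck ring*, Duke Math. J. 164 (2015), 1139–1185.

[Wei99] M. Weiss, *Embeddings from the point of view of immersion theory I*, Geom. Topol. 3 (1999), 67–101.
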